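# Global well-posedness below $H^{1/2}$ and scattering for the energy-critical wave equation on $\mathbb R^3$ with random data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the defocusing quintic wave equation on $\mathbb R^3$ is almost surely globally well-posed for Wiener-randomized data in $H^s\times H^{s-1}$ with $s>2/5$. This improves the range $s>1/2$ of Oh and Pocovnicu. For $s$ close to $1$ we prove almost sure scattering, with no smallness, symmetry or decay assumption. We also show that the Strichartz norms of finite-energy solutions are bounded by a polynomial in the energy.

## 1. Introduction

We study real solutions of
$$\Box u+u^5=0\quad\text{on }\mathbb R\times\mathbb R^3,\qquad \Box=\partial_t^2-\Delta. \tag{1.1}$$
Let $\psi$ be smooth and supported in $[-1,1]^3$, with $\psi(-\xi)=\overline{\psi(\xi)}$ and $\sum_{k\in\mathbb Z^3}\psi(\cdot-k)=1$. The Wiener randomization of a real pair $(u_0,u_1)\in\mathcal H^s:=H^s\times H^{s-1}$ is
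$$u_j^\omega=\sum_{k\in\mathbb Z^3}g_{k,j}(\omega)\,\psi(D-k)u_j,\qquad j=0,1.$$
As in [OP], the $g_{k,j}$ have mean zero, are uniformly subgaussian, and satisfy $g_{-k,j}=\overline{g_{k,j}}$. Up to this symmetry, their real and imaginary parts are independent. Let $z$ be the free wave with data $(u_0^\omega,u_1^\omega)$.

### Previous results

Oh and Pocovnicu [OP] proved almost sure global well-posedness of (1.1) for $s>1/2$, following Pocovnicu's work in dimensions four and five [Po]. To my knowledge this is still the best range. The analogous threshold for the power $p$ is $(p-3)/(p-1)$; see Sun–Xia [SX] and Latocca [La]. Lower regularity and large-data scattering are left open in [OP, Remark 1.6(iv),(v)].

Probabilistic scattering for (1.1) is known for small data (Lührmann–Mendelson [LM]) and for radial data under a radial randomization (Bringmann [Br1]). In four dimensions it is known for data that are radial before randomization [DLM], and for randomizations that also act in physical space [Br2, Sp].

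For solutions of finite energy $E$, the best bound I know is Tao's $\|u\|_{L^4L^{12}}\le C(1+E)^{CE^{105/2}}$ [Ta]. He tentatively conjectured a polynomial bound, which is known for radial solutions [GSV].

### New results

**Theorem 1.1.** Let $2/5<s<1$ and $(u_0,u_1)\in\mathcal H^s$. Almost surely, (1.1) with data $(u_0^\omega,u_1^\omega)$ has a global solution $u=z+v$ with
$$(v,v_t)\in C(\mathbb R;\mathcal H^1),\qquad v\in L^5_{\rm loc}(\mathbb R;L^{10}).$$
It is unique in this class.

**Theorem 1.2.** There is an absolute constant $s_*<1$ with the following property. If $s_*<s<1$, then almost surely $u\in L^5(\mathbb R;L^{10})$, and there are finite-energy free waves $v_\pm$ such that
$$\|\nabla_{t,x}(u-z-v_\pm)(t)\|_{L^2}\to0\quad\text{as }t\to\pm\infty.$$

**Theorem 1.3.** There is an absolute constant $C$ such that every solution of (1.1) with finite energy $E$ satisfies
$$\|u\|_{L^4L^{12}}+\|u\|_{L^5L^{10}}+\|u\|_{L^8(\mathbb R^4)}\le C(1+E)^C.$$

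The range $0\le s\le2/5$ remains open. I have not computed $s_*$ or the exponent in Theorem 1.3.

### Method and sources

Serre [Se1] proved a determinant inequality for positive tensors. The stress-energy tensor of a wave equation is not positive [Se2, §4.1]. We show that for (1.1) it becomes positive after averaging at scale $\ell$ and adding $C\ell^{-3}I$. We combine this with the Lorentz invariance of $L^8(\mathbb R^4)$: a piece of the solution that moves in nearly one direction can be boosted to much smaller energy.

Several ingredients have precedents.

- Adding an auxiliary tensor to obtain a bilinear bound follows [Se3].
- Lowering the energy by a boost appears in [KM].
- Putting the low frequencies of $z$ into the finite-energy part comes from [BT], and (5.6) is a form of the integration by parts in [OP].
- Section 6 uses Bourgain's induction on energy [Bo], a smallest concentration ball as in [Ta], and a Morawetz estimate of the type in [Na, Sh].

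Sections 3–5 prove Theorem 1.1. Sections 6 and 7 prove Theorems 1.3 and 1.2.

## 2. Preliminaries

Write $\partial=(\partial_t,\nabla)$, $L^qL^r=L^q_tL^r_x$ and $L^q=L^q(\mathbb R^4)$. The norm of $L^q(\mathbb R^3)$ is $\|\cdot\|_q$. Inhomogeneous Littlewood–Paley pieces are written $z_M$, $z_{\le N}$, $z_{>N}$.

Cubes are axis-parallel cubes in $\mathbb R^4$. The cube $KQ$ is the concentric dilate of $Q$, and $Q^*=10Q$. The letter $\Lambda$ denotes a proper orthochronous Lorentz matrix, with Euclidean operator norm $|\Lambda|=|\Lambda^{-1}|$.

We work with the forced equation
$$\Box v+v^5=f. \tag{2.1}$$
Solutions are understood to satisfy $(v,v_t)\in C(\dot H^1\times L^2)$ and $v\in L^5_{\rm loc}L^{10}$. We use four known facts.

**(F1) Strichartz estimates** [KT]. On any time interval containing $t_0$,
$$\|\partial v\|_{L^\infty L^2}+\|v\|_{L^4L^{12}\cap L^5L^{10}\cap L^8}\lesssim\|\partial v(t_0)\|_2+\|\Box v\|_{L^1L^2}.$$

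**(F2) Local theory.** The following are standard consequences of (F1) for $\Box v+(v+\zeta)^5=f$ with $\zeta\in L^5L^{10}$ and $f\in L^1L^2$; see [SS, Po, OP].

- Solutions exist locally, are unique, and have finite speed of propagation.
- They continue as long as their $L^5L^{10}$ norm is finite. This norm is small if the data, $\zeta$ and $f$ are small.
- They are smooth if the data, $\zeta$ and $f$ are in $C_c^\infty$.
- If the data, $\zeta$ and $f$ converge and the solutions stay bounded in $L^5L^{10}$, then the solutions converge in the norms of (F1).

**(F3) Large data** [BG, Ta]. Finite-energy solutions of (1.1) are global, and the norms in (F1) are bounded by a function of the energy. The same then holds for (2.1), with a bound depending on the initial energy and $\|f\|_{L^1L^2}$. Indeed, the energy is controlled by (2.3) below, and one compares with (1.1) on intervals where $\|f\|_{L^1L^2}$ is small.

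**(F4) Serre's inequality** [Se1, Theorem 2.3]. If $S$ is a smooth, compactly supported field of positive semidefinite symmetric $4\times4$ matrices on $\mathbb R^4$, then
$$\int(\det S)^{1/3}\lesssim\|\operatorname{div}S\|_{L^1}^{4/3}.$$

Call $(v,f)$ a *smooth pair* if it solves (2.1), $f\in C_c^\infty(\mathbb R^4)$, and $v$ is smooth and supported in $\{|x|\le|t|+R\}$ for some $R$. This class is invariant under translations, scaling and Lorentz transformations.

Let $\eta=\operatorname{diag}(-1,1,1,1)$ and $g=(-v_t,\nabla v)$. The stress-energy tensor satisfies
$$\mathsf T=g\otimes g+\Big(\tfrac12(v_t^2-|\nabla v|^2)-\tfrac16v^6\Big)\eta,\qquad \operatorname{div}\mathsf T=-fg. \tag{2.2}$$
Put $e=\mathsf T^{00}=\frac12|\partial v|^2+\frac16v^6$. For $n\in S^2$ put
$$e_n=e-n_j\mathsf T^{0j}=\tfrac12|\nabla v+nv_t|^2+\tfrac16v^6.$$
The energy and momentum are $E_v(t)=\int e\,dx$ and $P_v^j(t)=\int\mathsf T^{0j}dx$. By (2.2) and Cauchy–Schwarz,
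$$E_v^{1/2}\text{ and }(E_v-n\cdot P_v)^{1/2}\text{ vary in time by at most }\|f\|_{L^1L^2}. \tag{2.3}$$

For a smooth pair, let $(E^-,P^-)$ be the energy and momentum before the forcing begins. By the divergence theorem they transform as a four-vector. So if $\Lambda$ is the boost in direction $n$ with $|\Lambda|=\gamma$, the energy of $v\circ\Lambda$ before its forcing begins is
$$\frac\gamma2(E^--n\cdot P^-)+\frac1{2\gamma}(E^-+n\cdot P^-). \tag{2.4}$$

**Lemma 2.1.** Let $(v,f)$ be a smooth pair, $Q$ a cube of side $r$, $n\in S^2$ and $a\ge b>0$. Suppose
$$\frac1r\int_{Q^*}e\le a,\qquad \frac1r\int_{Q^*}(e_n+r^{-2}v^2)+\|f1_{Q^*}\|_{L^1L^2}^2\le b. \tag{2.5}$$
Then $\sup_t\int v^61_Q\,dx\lesssim b$. Moreover, there are a smooth pair $(\tilde v,\tilde f)$ and a boost $\Lambda$ such that $\tilde v=v$ on $Q$, $|\tilde f|\le|f|1_{Q^*}$, $|\Lambda|=\sqrt{a/b}$, and
$$\sup_tE_{\tilde v\circ\Lambda}(t)\lesssim\sqrt{ab}+\|\tilde f\circ\Lambda\|_{L^1L^2}^2.$$

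*Proof.* Center $Q$ at the origin. Choose $|t_0|\le r/2$ such that, at time $t_0$, the integrals of $e$ and $e_n+r^{-2}v^2$ over $|x|\le4r$ are at most $3a$ and $3b$. The diamond $\{|x|+|t-t_0|\le2r\}$ contains $Q$.

Multiply the data at $t_0$ by a cutoff equal to $1$ on $|x|\le2r$ and supported in $|x|<4r$. Multiply $f$ by a cutoff equal to $1$ on the diamond and supported in $Q^*$. The resulting solution $\tilde v$ equals $v$ on the diamond.

At time $t_0$ we have $E_{\tilde v}\lesssim a$ and $E_{\tilde v}-n\cdot P_{\tilde v}\lesssim b$. By (2.3) these bounds hold at all times. The first conclusion follows from $e_n\ge v^6/6$. The second follows from (2.4) and from (2.3) in the boosted frame. ∎

## 3. A determinant estimate

For a cube $Q$ of side $r$ define
$$a(Q)=1+\frac1r\int_Qe,\qquad b(Q)=1+\min_{n\in S^2}\frac1r\int_Qe_n,\qquad m(Q)=\frac1r\int_Qv^6.$$
Then $1\le b\le a$. Each quantity is increasing, up to constants, under inclusion of cubes of comparable size.

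**Lemma 3.1.** Let $G\ge0$ be a symmetric $4\times4$ matrix and $q=-\operatorname{tr}(\eta G)$. Suppose $\mu,h\ge0$ and $|q-\mu|\le\mu/10+h$. Set $H=G+(q/2-\mu/6)\eta$. Then the eigenvalues $\lambda_1\ge\dots\ge\lambda_4$ of $S=H+3hI$ satisfy
$$\lambda_4\ge h,\qquad \lambda_1\lambda_3\lambda_4\gtrsim\mu^3,\qquad \lambda_2\gtrsim H^{00}-|(H^{01},H^{02},H^{03})|.$$

*Proof.* If $\eta(\xi,\xi)=-1$, complete $\xi$ to an $\eta$-orthonormal basis $\xi,\xi_1,\xi_2,\xi_3$. Then $q=G(\xi,\xi)-\sum_jG(\xi_j,\xi_j)\le G(\xi,\xi)$. Hence $G+k\eta\ge0$ for $0\le k\le\max(q,0)$. It follows that $G+k\eta\ge-hI$ for $0\le k\le9\mu/10$.

Write $q/2-\mu/6=k_0+k_1$ with $|k_0-\mu/3|\le\mu/20$ and $|k_1|\le h/2$. Taking $k=k_0\pm\mu/4$ gives
$$S\pm\tfrac\mu4\eta\ge hI.$$
Thus $\lambda_4\ge h$, and testing on spatial vectors gives $\lambda_3\ge\mu/4$. By polarization,
$$\tfrac\mu4|\eta(\xi,\xi')|\le S(\xi,\xi)^{1/2}S(\xi',\xi')^{1/2}.$$
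Take $\xi$ a unit eigenvector for $\lambda_4$ and $\xi'=\eta\xi$. This gives $\lambda_1\lambda_4\ge\mu^2/16$.

Finally, write $S=\lambda_1\nu\otimes\nu+O(\lambda_2)$ with $\nu=(\nu_0,\nu')$ a unit vector. We have $\operatorname{tr}(\eta S)=O(\mu+h)=O(\lambda_2)$, so $\lambda_1\big|\nu_0^2-|\nu'|^2\big|\lesssim\lambda_2$. Therefore
$$H^{00}-|(H^{0j})_j|=\lambda_1|\nu_0|(|\nu_0|-|\nu'|)+O(\lambda_2)=O(\lambda_2).\qquad∎$$

**Proposition 3.2.** Fix a cube $\Omega$ and $K\ge1$. Let $\mathcal Q$ be a partition of $\Omega$ into cubes of sufficiently small side $\ell$. For a smooth pair $(v,f)$ put
$$\mathcal R=\sup\Big\{\Big|\int\phi f\,\partial v\Big|:\ \phi\in C_c^\infty(3\Omega),\ |\phi|+\ell|\partial\phi|\le1\Big\},$$
$$D=\ell^{-3}+\int_{3\Omega}e+\ell^{-1}\int_{3\Omega}|vf|+\mathcal R.$$
Then, with constants depending only on $K$ and the side of $\Omega$,
$$\sum_{Q\in\mathcal Q}b(KQ)^{1/3}m(KQ)\lesssim D^{4/3}, \tag{3.1}$$
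$$\sum_{Q\in\mathcal Q}a(KQ)\,b(KQ)\lesssim D^2. \tag{3.2}$$

*Proof.* Take $\varphi\in C_c^\infty(\mathbb R^4;[0,1])$ equal to $1$ on $[-K,K]^4$. Let $\rho=\ell^{-4}\varphi^3(\cdot/\ell)$, and let a bar denote convolution with $\rho$. Put $G=\overline{g\otimes g}$ and $\mu=\overline{v^6}$. The identity
$$v_t^2-|\nabla v|^2=v^6+\tfrac12\Box(v^2)-vf$$
gives $q-\mu=\frac12v^2*\Box\rho-\overline{vf}$. Since $|\Box(\varphi^3)|\lesssim\varphi$, Young's inequality gives
$$\ell^{-2}v^2|\Box(\varphi^3)|\le\tfrac15v^6\varphi^3+C\ell^{-3}1_{\operatorname{supp}\varphi}.$$
So Lemma 3.1 applies at every point, with $H=\overline{\mathsf T}$ and $h=C\ell^{-3}+\overline{|vf|}$. The matrix $S=\overline{\mathsf T}+3hI$ is therefore positive. On $Q\in\mathcal Q$ its eigenvalues satisfy
$$\lambda_1\gtrsim\ell^{-3}a(KQ),\qquad\lambda_2\gtrsim\ell^{-3}b(KQ),\qquad\lambda_1\lambda_3\lambda_4\gtrsim\ell^{-9}m(KQ)^3.$$

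Let $\chi\in C_c^\infty(2\Omega;[0,1])$ equal $1$ on $\Omega$. By (2.2),
$$\|\operatorname{div}(\chi S)\|_{L^1}\lesssim\int_{2\Omega}\big(|S|+|\partial h|+|\overline{f\partial v}|\big)\lesssim D,$$
where the last integrand contributes $O(\mathcal R)$ by duality. Now (F4) gives (3.1).

For (3.2), choose bump functions $\phi_Q\ge1_Q$ with $\|\partial\phi_Q\|_{L^1}\lesssim\ell^3$, and numbers $k_Q\ge0$. Apply (F4) to $\chi S+\ell^{-3}\sum_Qk_Q\phi_QI$. With $x_Q=a(KQ)b(KQ)$, this gives
$$\sum_Q(x_Qk_Q^2)^{1/3}\lesssim\Big(D+\sum_Qk_Q\Big)^{4/3}.$$
The choice $k_Q=Dx_Q/\sum_{Q'}x_{Q'}$ yields (3.2). ∎

## 4. A nearly quadratic local bound

Fix $\alpha\in[3/2,2)$. Put $d=1-\alpha/2$ and $\kappa=2-2/\alpha$, so that $\kappa+2d/\alpha=1$. Constants in this section may depend on $\alpha$.

We need a version of the $L^\alpha L^2$ norm that behaves well under boosts. Define
$$\|h\|_*^2=\sup\sum_i|\Lambda_i|^{-2d/\alpha}\,\|(h1_{U_i})\circ\Lambda_i\|_{L^\alpha L^2}^2.$$
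The supremum is over finite families of disjoint measurable sets $U_i$ and Lorentz matrices $\Lambda_i$. This norm is monotone in $|h|$ and dominates the $L^\alpha L^2$ norm. It also has the following properties.

**(N1)** $\|h\circ\Lambda\|_*\le|\Lambda|^{d/\alpha}\|h\|_*$.

**(N2)** If $V$ is the disjoint union of the sets $V_j$, then
$$\sum_j\|h1_{V_j}\|_*^2\le\|h1_V\|_*^2,\qquad\|h1_V\|_*^\alpha\le\sum_j\|h1_{V_j}\|_*^\alpha.$$

**(N3)** If $h$ is supported in a cube of side $r$, then
$$\|h\|_*\lesssim r^{d/\alpha}\|h\|_{L^2},\qquad\|h\circ\Lambda\|_{L^1L^2}^2\lesssim|\Lambda|\,r^\kappa\|h\|_*^2.$$

Property (N1) follows from $|\Lambda\Lambda_i|\le|\Lambda||\Lambda_i|$. The first part of (N2) follows by merging families. The second part holds for $L^\alpha L^2$ because $\alpha\le2$, and passes to $\|\cdot\|_*$ by the triangle inequality in $\ell^{2/\alpha}$. For (N3), note that $h\circ\Lambda$ is supported in a time interval of length $2|\Lambda|r$, and use Hölder's inequality and $\det\Lambda=1$.

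For a cube $Q$ of side $r$ put
$$F(Q)=r^\kappa\|f1_{Q^*}\|_*^2,\qquad\hat a(Q)=a(Q^*)+F(Q),\qquad\hat b(Q)=b(Q^*)+F(Q).$$

**Proposition 4.1.** For every smooth pair and every cube $Q$ of side $r$,
$$\|v^41_Q\|_*^\alpha\lesssim r^d\,\hat a(Q)^{1+2d}\,\hat b(Q).$$

*Proof.* Fix $\bar E\ge1$. Let $\Gamma$ be the least constant such that
$$\|v^41_Q\|_*^\alpha\le\Gamma r^dE^{2+2d} \tag{4.1}$$
for all $1\le E\le\bar E$, all smooth pairs, and all cubes of side $r$ satisfying
$$\sup_tE_v(t)+r^\kappa\|f\|_*^2\le E. \tag{4.2}$$
Under (4.2), $\|f\|_{L^1L^2}^2\le E$ on the time interval of $Q$. So $\Gamma<\infty$ by (F3) and (N3).

*Step 1: localization.* We claim that there is $C_0\ge1$ such that
$$\|v^41_Q\|_*^\alpha\lesssim\Gamma r^d\hat a^{1+2d}\hat b\qquad\text{whenever }C_0(\hat a\hat b)^{1/2}\le\bar E. \tag{4.3}$$
By (N3) and $r^{-2}v^2\le v^6+r^{-3}$, Lemma 2.1 applies with $(a,b)=(C\hat a,C\hat b)$. It gives a boost with $|\Lambda|=\gamma=(\hat a/\hat b)^{1/2}$. The set $\Lambda^{-1}Q$ lies in a cube of side $2\gamma r$. By (N1) and (N3),
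$$\|\tilde f\circ\Lambda\|_{L^1L^2}^2+(2\gamma r)^\kappa\|\tilde f\circ\Lambda\|_*^2\lesssim\gamma F(Q)\le(\hat a\hat b)^{1/2}.$$
Thus the boosted pair and this cube satisfy (4.2) with $E=C_0(\hat a\hat b)^{1/2}$. Apply (4.1) and undo the boost using (N1). The result is
$$\|v^41_Q\|_*^\alpha\lesssim\gamma^d\,\Gamma(\gamma r)^d(\hat a\hat b)^{1+d},$$
which is (4.3).

*Step 2: $\Gamma$ is bounded independently of $\bar E$.* Together with (4.3), this proves the proposition.

Assume (4.2). By scaling, take $r=1$. Let $L$ be a large integer. If $E\le L^3$, then (4.1) holds with a constant $C(L)$, by (F3).

If $E>L^3$, divide $Q$ into cubes $Q'$ of side $1/L$. Use Proposition 3.2 with $\Omega=Q$ and $K=10$. Since $\|v(t)\|_6\lesssim E^{1/6}$ and $\|f1_{3Q}\|_{L^1L^2}\lesssim E^{1/2}$, we have $D\lesssim L^3+E+LE^{2/3}\lesssim E$. By (N2) and bounded overlap, $\sum F(Q')\lesssim E$. Also $\hat a(Q')\lesssim E$. So (3.2) gives
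$$\sum_{Q'}\hat a(Q')\hat b(Q')\lesssim E^2,$$
with a constant independent of $L$.

Each $Q'$ satisfies
$$\|v^41_{Q'}\|_*^\alpha\lesssim\Gamma L^{-d}E^{2d}\,\hat a(Q')\hat b(Q').$$
If $C_0(\hat a\hat b)^{1/2}\le E$, this follows from (4.3). Otherwise $E^2\le C_0^2\hat a\hat b$, and it follows from (4.1) applied to $(v,f)$ and $Q'$.

Summing with (N2), we conclude that $\Gamma\le\max\{C(L),\,CL^{-d}\Gamma\}$. Choose $L$ with $CL^{-d}\le1/2$. ∎

## 5. Proof of Theorem 1.1

**Proposition 5.1.** Fix $\varepsilon>0$, $Z\ge1$ and a cube $\Omega$. Let $N$ be a sufficiently large dyadic number and $E=N^{6/5}$. Let $\zeta=\sum_{M>N}\zeta_M$ be a finite dyadic sum with
$$\zeta_M\in C_c^\infty(\Omega),\qquad|\zeta_M|+M^{-1}|\partial\zeta_M|\le ZM^{-2/5-\varepsilon}.$$
Let $w$ solve $\Box w+(w+\zeta)^5=0$ with $C_c^\infty$ data and $E_w(0)\le E/2$. Then
$$\|w\|_{L^5L^{10}}\le C(N,\varepsilon,Z,\Omega).$$

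*Proof.* For $0\le\theta\le1$, let $w_\theta$ solve the equation with $\theta\zeta$ in place of $\zeta$. Then $w_\theta+\theta\zeta$ solves (2.1) with forcing $\theta\Box\zeta$. By (F2) and (F3), $w_\theta$ is global and smooth, and $\sup_tE_{w_\theta}$ is continuous in $\theta$. At $\theta=0$ this supremum is at most $E/2$.

We will show that $\sup_tE_w\le E$ implies $\sup_tE_w\le3E/4$. Each $\theta\zeta$ satisfies the same hypotheses as $\zeta$, so continuity then gives $\sup_tE_w\le E$.

Assume therefore that $\sup_tE_w\le E$. Put $f=w^5-(w+\zeta)^5$, so that $(w,f)$ is a smooth pair. Let $\sigma=N^{-2/5-\varepsilon}$. Let $\mathcal Q$ partition $\Omega$ into cubes of side $\ell\sim N^{-2/5}=E^{-1/3}$. Then
$$|f|\lesssim\sigma(w^4+1)1_\Omega,\qquad\sigma^2\ell E\sim N^{-2\varepsilon}. \tag{5.1}$$

We write $X\lessapprox Y$ for $X\le CN^{C'd}Y$, where $C'$ is absolute and $C$ may depend on $\varepsilon,Z,\Omega,d$. We take $d$ sufficiently small relative to $\varepsilon$.

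*Step 1: the forcing is negligible at scale $\ell$.* Put $y(Q)=\|w^41_Q\|_*^2$, and consider any cube $Q$ of side $r\le\ell$. If $F(Q)\lesssim E$, Proposition 4.1 gives
$$y(Q)\lessapprox a(Q^*)b(Q^*)+EF(Q)\lesssim E^2. \tag{5.2}$$
By (5.1) and $r^\kappa\le\ell^\kappa\lessapprox\ell$, we always have
$$EF(Q)\lessapprox N^{-2\varepsilon}\big(1+\max_{Q'}y(Q')\big), \tag{5.3}$$
where $Q'$ runs over the $10^4$ cubes of side $r$ tiling $Q^*$.

Let $\mathcal F(r)$ be the supremum of $F(Q)$ over cubes of side $r$. Then $\mathcal F(r)\to0$ as $r\to0$, and $\mathcal F(2r)\lesssim\mathcal F(r)$. If $\mathcal F(r)\le E$ and $2r\le\ell$, then (5.2) and (5.3) give $\mathcal F(2r)\lessapprox N^{-2\varepsilon}E$, so $\mathcal F(2r)\le E$. By induction,
$$\mathcal F(\ell)\le E. \tag{5.4}$$

For cubes of side $\ell$ we now have $y(Q)\le N^3$ and
$$y(Q)\le CN^{C'd}a(Q^*)b(Q^*)+N^{-\varepsilon}\max_{Q'}y(Q').$$
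Iterate this $\lceil3/\varepsilon\rceil$ times. For some $K=K(\varepsilon)\ge3$ we obtain $y(3Q)\lessapprox a_Qb_Q$, where
$$a_Q=a(KQ),\qquad b_Q=b(KQ),\qquad m_Q=m(KQ).$$

Let $\alpha'$ be the exponent conjugate to $\alpha$. Interpolation between $L^2L^2$ and $L^\infty L^2$ gives
$$\|1_{3Q}\partial w\|_{L^{\alpha'}L^2}\lesssim(\ell a_Q)^{1/2}\big(E/(\ell a_Q)\big)^{d/\alpha}\lessapprox(\ell a_Q)^{1/2}.$$
By Hölder's inequality,
$$\int_{3Q}w^4|\partial w|\lessapprox\ell^{1/2}a_Qb_Q^{1/2}. \tag{5.5}$$

*Step 2: a second local estimate.* Let $\Psi\in C_c^\infty(3Q)$ satisfy $|\Psi|+M^{-1}|\partial\Psi|\lesssim1$. For $A>0$ write $w^5=W_1+W_2$, where $W_1=\operatorname{sgn}(w)\min(|w|,A)^5$. Then $|\partial W_1|\le5A|w|^3|\partial w|$ and $|W_2|\le w^6/A$. Integrating by parts in the $W_2$ term gives
$$\Big|\int\Psi\,\partial(w^5)\Big|\lesssim\ell\big(A(m_Qa_Q)^{1/2}+MA^{-1}m_Q\big).$$
Optimizing in $A$, we get
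$$\Big|\int\Psi\,\partial(w^5)\Big|\lesssim M^{1/2}\ell\,m_Q^{3/4}a_Q^{1/4}. \tag{5.6}$$
The same integral is also controlled by (5.5). The geometric mean of (5.5) and (5.6), with weights $1/3$ and $2/3$, gives
$$\Big|\int\Psi\,\partial(w^5)\Big|\lessapprox M^{1/3}\ell^{5/6}\,a_Q^{1/2}\big(b_Q^{1/3}m_Q\big)^{1/2}. \tag{5.7}$$

*Step 3: summation.* Let $\mathcal R$ and $D$ be as in Proposition 3.2 for the pair $(w,f)$. Since $\ell^{-1}\int|wf|\lesssim\ell^{-1}\sigma E^{5/6}\lesssim E$, we have $D\lesssim E+\mathcal R$. Also
$$\sum_{Q\in\mathcal Q}a_Q\lesssim\ell^{-4}+E/\ell\lesssim E^{4/3}.$$

Let $\phi$ be a test function in the definition of $\mathcal R$. Since $|f+5\zeta w^4|\lesssim\sigma^2(|w|^3+1)1_\Omega$,
$$\int\phi f\,\partial w=-\sum_{M>N}\int\phi\zeta_M\,\partial(w^5)+O(\sigma^2E).$$
Insert a partition of unity $\{\phi_Q\}_{Q\in\mathcal Q}$ on $\Omega$, with $\phi_Q$ supported in $3Q$ and $|\partial\phi_Q|\lesssim\ell^{-1}$. Because $\ell^{-1}\lesssim M$, estimate (5.7) applies to $\Psi=M^{2/5+\varepsilon}\phi\phi_Q\zeta_M$. Sum in $Q$ using Cauchy–Schwarz and (3.1), and then sum in $M$:
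$$\mathcal R\lessapprox\sigma^2E+N^{1/3-2/5-\varepsilon}\ell^{5/6}E^{2/3}D^{2/3}\lesssim N^{-\varepsilon}E^{1/3}(E+\mathcal R)^{2/3}.$$
As $\mathcal R$ is finite, it follows that $\mathcal R=o(E)$ as $N\to\infty$.

*Step 4: the energy.* We have $E_w(t)-E_w(0)=\int_0^t\!\int fw_t$. Replace the sharp time cutoff by one that is smooth at scale $\ell$. The resulting integral is $O(\mathcal R)$.

The error is supported in two time slabs of width $\ell$. The cubes of $\mathcal Q$ meeting these slabs satisfy $\sum a_Q\lesssim\ell^{-3}+E\lesssim E$. By (5.1), (5.5) and $b_Q\lesssim E$, the error is $\lessapprox\sigma\ell^{1/2}E^{3/2}\sim N^{-\varepsilon}E$. Hence $E_w(t)\le E/2+o(E)$, which closes the continuity argument.

In particular, (5.4) holds. By (N3) it bounds $\|f\|_{L^1L^2}$ in terms of $N$ and $\Omega$. Now (F3) finishes the proof. ∎

**Proof of Theorem 1.1.** Choose $\varepsilon>0$ with $2/5+\varepsilon<s$. We use [OP, Proposition 3.3]: for randomized data in $\mathcal H^\delta$ with $\delta>0$, the functions $z$ and $\langle\nabla\rangle^{-1}z_t$ are almost surely bounded on every slab $[-T,T]\times\mathbb R^3$. Apply it to $\langle\nabla\rangle^{2/5+\varepsilon}(u_0,u_1)$. Almost surely, for every $T$,
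$$|z_M|+M^{-1}|\partial z_M|\le C_{\omega,T}M^{-2/5-\varepsilon}\quad\text{for }|t|\le T.$$
The data also lie in $\mathcal H^s$ almost surely. Fix such an $\omega$. Interpolating between $L^2$ and $L^\infty$ gives $z\in L^5_{\rm loc}L^{10}$ and $z(0)\in L^6(\mathbb R^3)$. Hence
$$E_{z_{\le N}}(0)\le C_\omega N^{2-2s}=o(N^{6/5}). \tag{5.8}$$

Let $v$ be the maximal solution of $\Box v+(v+z)^5=0$ with zero data. Suppose its forward lifespan $T$ is finite.

Choose $R$ so that $z1_{|x|>R}$ is small in $L^5([0,T];L^{10})$. By small-data theory and finite speed of propagation, $v$ has finite $L^5L^{10}$ norm on $\{0\le t<T,\ |x|>R+t\}$.

Next take $\chi\in C_c^\infty(\mathbb R^4)$ equal to $1$ on $[0,T]\times\{|x|\le R+2T\}$. Fix $N$ large. Let $w$ solve $\Box w+(w+\chi z_{>N})^5=0$ with the data of $z_{\le N}$. Approximate these data by $C_c^\infty$ data, and $\chi z_{>N}$ by finite sums of the $\chi z_M$. By (5.8), Proposition 5.1 bounds the approximate solutions uniformly in $L^5L^{10}$. By (F2), $w$ is global and lies in $L^5L^{10}$.

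By finite speed of propagation, $v=w-z_{\le N}$ on $\{0\le t<T,\ |x|\le R+2T-t\}$. The two regions cover $[0,T)\times\mathbb R^3$. So $v\in L^5([0,T);L^{10})$, which contradicts the continuation criterion.

Negative times are treated in the same way. Uniqueness is part of (F2), and $v\in C(\mathbb R;L^2)$ follows by integrating $v_t$. ∎

## 6. The polynomial spacetime bound

For $E\ge1$, say that a smooth pair satisfies $(H_E)$ if
$$\sup_tE_v(t)\le E,\qquad\|f\circ\Lambda\|_{L^1L^2}\le E^{-30}\ \text{ for all }|\Lambda|\le E^{30}. \tag{$H_E$}$$

**Theorem 6.1.** There are absolute constants $C_*$ and $p$ such that $(H_E)$ implies $J:=\int_{\mathbb R^4}v^8\le C_*E^p$.

We first record that $(H_E)$ implies
$$\|v\|_{L^4L^{12}}^4\lesssim E^6(1+J). \tag{6.1}$$
Indeed, $\|v\|_{L^5L^{10}}^5\le\|v\|_{L^8}^2\|v\|_{L^4L^{12}}^3$. On an interval where $\|v\|_{L^8}^2\ll E^{-1}$, (F1) and continuity therefore give $\|v\|_{L^4L^{12}}\lesssim E^{1/2}$. The time axis is a union of $O(1+E^4J)$ such intervals.

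Next let $r=|x|$ and $y=(|t|-r)/(|t|+r)$. Write $\nabla_{\rm ang}$ for the angular part of $\nabla$, and put
$$L_\pm v=\operatorname{sgn}(t)\,v_t\pm(v_r+v/r),\qquad\mathcal D=(L_+v)^2+y^2(L_-v)^2+|\nabla_{\rm ang}v|^2+v^6.$$

**Lemma 6.2.** Under $(H_E)$, we have $\displaystyle\int_{\mathbb R^4}\frac{\mathcal D}{|t|+r}\lesssim E$.

*Proof.* By time reversal it suffices to treat $t>0$. Let $\partial_\pm=\partial_t\pm\partial_r$, and put
$$I_\pm=r^2\!\int_{S^2}(L_\pm v)^2,\qquad U=r^2\!\int_{S^2}\big(|\nabla_{\rm ang}v|^2+\tfrac13v^6\big),\qquad U_1=r\!\int_{S^2}\big(2|\nabla_{\rm ang}v|^2+\tfrac43v^6\big).$$
Multiplying the equation for $rv$ by $2\partial_\pm(rv)$ and integrating over $S^2$ gives
$$\partial_\mp I_\pm+\partial_\pm U\pm U_1=2r^2\int_{S^2}f\,L_\pm v.$$
Multiply the identity for $I_+$ by $6-y$ and the identity for $I_-$ by $y^2$. Add them and integrate by parts over $0<t<T$, $r>0$.

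We have $\partial_-y=2/(t+r)$, $\partial_+y=-2y/(t+r)$ and $U_1\ge2U/r$. So the bulk integrand is
$$\frac{2I_++4y^2I_--6yU}{t+r}+(6-y-y^2)U_1\ \ge\ \frac{2I_++4y^2I_-+2U}{t+r}.$$
The boundary $r=0$ adds the nonnegative term $16\pi\int v(t,0)^2dt$ to the same side. The time boundary terms and the forcing term are $O(E)$ by Hardy's inequality. Let $T\to\infty$. ∎

Given $c>0$, call a ball $B\subset\mathbb R^3$ *heavy at time $t$* if $\int_Be(t,x)\,dx\ge(1-c)E$.

**Lemma 6.3.** There is an absolute $c\in(0,1/10)$ such that the following holds for large $E$. Assume $(H_E)$ and $\sup_t|P_v(t)|\le2E/3$. If $B(x_i,R_i)$ is heavy at time $t_i$ for $i=0,1$, then
$$|t_1-t_0|+|x_1-x_0|\lesssim R_0+R_1.$$

*Proof.* Take $(t_0,x_0)=(0,0)$ and $t_1=T\ge0$. By the local energy inequality, for $t\ge0$ the energy outside $|x|\le R_0+t$ is at most $2cE$. Hence $|x_1|\le T+R_0+R_1$. It remains to exclude $R_0+R_1<cT$, so suppose this holds.

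Let $\chi(x)\ge0$ be a cutoff at scale $T$, equal to $1$ on $|x|\le2T$ and supported in $|x|\le3T$. Set
$$W(t)=\int\chi\,(x_j\mathsf T^{0j}-vv_t)\,dx.$$
By (2.1) and (2.2),
$$W'=\int\chi\big(\tfrac12|\partial v|^2+\tfrac12v^6\big)+\int\big(x_j\partial_i\chi\,\mathsf T^{ij}+v\nabla v\cdot\nabla\chi\big)-\int\chi f\,(x\cdot\nabla v+v).$$
We have $\|v(t)\|_{L^2(|x|\le3T)}\lesssim TE^{1/6}$, and the support of $\nabla\chi$ carries energy at most $2cE$ for $0\le t\le T$. So for large $E$,
$$W(T)-W(0)\ge(1-Cc)TE,$$
with $C$ independent of $c$.

On the other hand, the two heavy balls give $W(0)=O(cTE)$ and
$$W(T)=x_1\cdot P_v(T)+O(cTE)\le(2/3+Cc)TE.$$
These bounds are contradictory if $c$ is small. ∎

**Proof of Theorem 6.1.** We will choose absolute constants in the following order: $c$ from Lemma 6.3, a small $\beta_0$, a large $p$, a large $E_0$, and $C_*\ge2$.

By (F3), $J$ is finite, and the theorem holds for $E\le E_0$ if $C_*$ is large. Let $E>E_0$, and assume the theorem for all energy bounds in $[1,(1-c/2)E]$.

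*Reductions.* Suppose $|P_v(t)|>2E/3$ at some time. Boost in the direction of $P_v(t)$ with $|\Lambda|=2$. By (2.3) and (2.4), the new energy is at most $\frac54E-\frac34\cdot\frac23E+o(E)\le0.9E$. Since $2(0.9E)^{30}\le E^{30}$, the boosted pair satisfies $(H_{0.9E})$. It has the same $J$, so the induction hypothesis applies.

If there is no heavy ball, then $(H_{(1-c)E})$ holds and we are again done.

In the remaining case Lemma 6.3 applies. Heavy balls of radius at most $1$ lie in a compact subset of spacetime, on which $e$ is bounded. So the radii of heavy balls have a positive infimum. After translating and rescaling, $B(0,1)$ is heavy at time $0$ and every heavy ball has radius at least $1/2$. By Lemma 6.3,
$$B(x,R)\text{ heavy at time }t\quad\Longrightarrow\quad R\gtrsim1+|t|+|x|. \tag{6.2}$$

For $X=(t,x)$ let $\|X\|=\max(|t|,|x|)$. Put $\mathcal A_0=\{\|X\|<2\}$, and for $j\ge1$ put
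$$\mathcal A_j=\{2^j\le\|X\|<2^{j+1}\},\qquad\tilde{\mathcal A}_j=\{2^{j-1}\le\|X\|\le2^{j+2}\}.$$
Define $\beta_j\ge0$ by $\beta_j^{15}=E^{-1}2^{-j}\int_{\tilde{\mathcal A}_j}\mathcal D$. Lemma 6.2 gives
$$\sum_{j\ge1}\beta_j^{15}\lesssim1. \tag{6.3}$$

*Step 1: a bound for every annulus.* By (6.2), $\mathcal A_j$ is covered by $O(1)$ diamonds $\{|t-t_0|+|x-x_0|<R\}$ with $R\sim2^j$ and $B(x_0,2R)$ not heavy at time $t_0$.

Cut off the data at $t_0$ between the radii $R$ and $2R$, and keep the same forcing. The cutoff $\chi$ satisfies $\|v\nabla\chi\|_2\lesssim E^{1/6}$. So the new solution has energy at most $(1-c)E+O(E^{2/3})\le(1-c/2)E$ at all times. It equals $v$ on the diamond. By induction,
$$\int_{\mathcal A_j}v^8\lesssim(1-c/2)^pC_*E^p. \tag{6.4}$$
We use this for $j=0$ and for the $O(\beta_0^{-15})$ indices with $\beta_j>\beta_0$.

*Step 2: on the other annuli the energy moves almost radially.* Suppose $\max(\beta_j,E^{-10})\le\beta\le\beta_0$. Cover $\mathcal A_j$ by the $O(\beta^{-4})$ cubes $Q$ of a grid of side $\beta2^j$ that meet it. Let $b_Q^0$ be the minimum over $n$ of the left side of the second condition in (2.5). We claim that, for each time $t$,
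$$\sum_{Q\text{ meeting }\{t\}\times\mathbb R^3}b_Q^0\lesssim\beta^2E. \tag{6.5}$$

First suppose that $|x|\ge2^{j-2}$ on $Q^*$. Let $(t_Q,x_Q)$ be the center of $Q$, and take $n=\pm x_Q/|x_Q|$ with the sign of $t_Q$. The direction $x/|x|$ varies by $O(\beta)$ on $Q^*$, so
$$e_n\lesssim\mathcal D+2^{-2j}v^2+\beta^2e\quad\text{on }Q^*.$$
If $Q^*$ meets $t=0$, this holds for either sign, because then $|y|\ge1/2$ on $Q^*$.

Every other $Q^*$ lies in
$$\mathcal C=\{|x|\le2^{j-1},\ \tfrac342^j\le|t|\le2^{j+2}\}\subset\tilde{\mathcal A}_j.$$
There $y\ge1/5$. Also
$$\int_{|x|\le R}(v_r+v/r)^2=\int_{|x|\le R}v_r^2+R^{-1}\int_{|x|=R}v^2.$$
Hence $\int_{\mathcal C}e\lesssim\int_{\mathcal C}\mathcal D$, and on these cubes we use $e_n\le2e$.

By Hölder's inequality, $2^{-3j}\int_{\tilde{\mathcal A}_j}v^2\lesssim(\beta^{15}E)^{1/3}$. Using bounded overlap, the sum in (6.5) is at most a constant times
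$$\beta^2E+\beta^{-1}\beta^{15}E+\beta^{-3}\beta^5E^{1/3}+\beta^{-3}E^{-60}\lesssim\beta^2E.$$
This proves (6.5).

*Step 3: annuli with $E^{-10}<\beta_j\le\beta_0$.* Take $\beta=\beta_j$ and $\gamma=\beta_j^{-1/10}\le E$. By (6.5), Lemma 2.1 applies to each cube with $a=CE$ and $b=C\gamma^{-2}E$.

The boosted pair has energy $O(E/\gamma)$. If $\beta_0$ is small, this is at most $E':=\gamma^{-1/2}E$, and $1\le E'\le(1-c/2)E$. Since $\gamma(E')^{30}\le E^{30}$, the boosted pair satisfies $(H_{E'})$. By induction and the Lorentz invariance of $L^8$,
$$\int_{\mathcal A_j}v^8\lesssim\beta_j^{p/20-4}C_*E^p.$$
For $p>380$, (6.3) shows that these annuli contribute $O(\beta_0^{p/20-19}C_*E^p)$ in total.

*Step 4: annuli with $\beta_j\le E^{-10}$.* Let $\mathcal U$ be their union, and take $\beta=E^{-10}$. By (6.5) and the first conclusion of Lemma 2.1, each such annulus satisfies $\|(v1_{\mathcal A_j})(t)\|_6^6\lesssim E^{-19}$ for all $t$.

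At a fixed time, the nonempty slices of the $\mathcal A_j$ are one ball and a sequence of dyadic annuli. So the Sobolev and Hardy inequalities give $\sum_j\|(v1_{\mathcal A_j})(t)\|_6^2\lesssim E$. It follows that $\|(v1_{\mathcal U})(t)\|_6^6\lesssim E^{1-38/3}$, and hence $\|v1_{\mathcal U}\|_{L^\infty L^6}^4\lesssim E^{-7}$. By Hölder's inequality and (6.1),
$$\int_{\mathcal U}v^8\le\|v1_{\mathcal U}\|_{L^\infty L^6}^4\|v\|_{L^4L^{12}}^4\lesssim E^{-1}(1+J).$$

*Conclusion.* With $C$ independent of $p$, we have shown
$$J\le C\big(\beta_0^{-15}(1-c/2)^p+\beta_0^{p/20-19}\big)C_*E^p+CE^{-1}(1+J).$$
Choose $p$ so that the first term is at most $\frac14C_*E^p$, and take $E_0\ge2C$. Then $J\le\frac12C_*E^p+1\le C_*E^p$. ∎

**Corollary 6.4.** There is an absolute $p_1\ge1$ with the following property. Let $E\ge16$, and let $v$ be a solution of (2.1), not necessarily smooth, with $E_v(0)\le E/4$. If $f$ satisfies the second condition in $(H_E)$, then
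$$\|v\|_{L^4L^{12}}+\|v\|_{L^5L^{10}}+\|v\|_{L^8}\le E^{p_1}.$$

*Proof.* Approximate the data by $C_c^\infty$ data, and truncate and mollify $f$. This does not increase any of the norms $\|f\circ\Lambda\|_{L^1L^2}$. By (2.3), the approximations satisfy $(H_E)$. Apply Theorem 6.1, (6.1) and interpolation, and pass to the limit using (F2). ∎

The case $f=0$ gives Theorem 1.3.

## 7. Proof of Theorem 1.2

Let $s_*=1-(1800+200p_1)^{-1}$ and $s_*<s<1$.

*Bounds for the free wave.* We argue as in [LM]. Khintchine's inequality [OP, Lemma 3.1] and Minkowski's inequality bound $\mathbb E\|z_M\|_{L^5}$ by the $\ell^2$ sum of the $L^5$ norms of the unit-frequency-cube pieces. For each piece, use Bernstein's inequality and the $L^5L^{10/3}$ Strichartz estimate for data in $\dot H^{2/5}\times\dot H^{-3/5}$ [KT]. The same argument applies to $\partial z_M$. For $M\ge2$ we get
$$\mathbb E\big(\|z_M\|_{L^5}+M^{-1}\|\partial z_M\|_{L^5}\big)\lesssim M^{2/5-s}\|(u_0,u_1)\|_{\mathcal H^s}.$$
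Since $s>9/10$, almost surely the expression in parentheses is at most $C_\omega M^{-1/2}$ for all $M\ge2$.

The Gagliardo–Nirenberg inequality gives $\|h\|_{L^5L^{10}}\lesssim\|h\|_{L^5}^{7/10}\|\nabla h\|_{L^5}^{3/10}$. Apply it to $h=z_M\circ\Lambda$ and sum over $M>N$. We obtain
$$\|z_{>N}\circ\Lambda\|_{L^5L^{10}}\le C_\omega|\Lambda|N^{-1/5}\quad\text{for all }\Lambda. \tag{7.1}$$

*The bootstrap.* Fix $\omega$ for which (7.1), (5.8) and the conclusion of Theorem 1.1 hold. Take $N$ large, and put
$$\zeta=z_{>N},\qquad w=u-\zeta,\qquad f=w^5-(w+\zeta)^5.$$
By (5.8) we may choose $E=C_\omega N^{2-2s}\ge16$ with $E_w(0)\le E/4$. Let $Y(T)=\|w\|_{L^5([0,T];L^{10})}$, and suppose $Y(T)\le2E^{p_1}$. Then $\|\Box w\|_{L^1([0,T];L^2)}\lesssim E^{5p_1}$.

By Duhamel's formula,
$$|w|1_{[0,T]}\le|h|+\int_0^T|h_\tau|\,d\tau,$$
where $h$ and $h_\tau$ are free waves with energy norms $\|\partial w(0)\|_2$ and $\|\Box w(\tau)\|_2$. Composition with $\Lambda$ multiplies the energy of a free wave by at most $|\Lambda|$. So (F1) gives
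$$\|(w1_{[0,T]})\circ\Lambda\|_{L^5L^{10}}\lesssim|\Lambda|E^{5p_1}.$$
Now use (7.1) and $|f|\lesssim|\zeta|(w^4+\zeta^4)$. For $|\Lambda|\le E^{30}$ we get
$$\|(f1_{[0,T]})\circ\Lambda\|_{L^1L^2}\le C_\omega N^{-1/5}E^{150+20p_1}\le E^{-30}.$$
The last inequality holds for large $N$, independently of $T$, because $(2-2s)(180+20p_1)<1/5$.

Corollary 6.4, applied with the forcing $f1_{[0,T]}$, now gives $Y(T)\le E^{p_1}$. By continuity this bound holds for all $T$. The same argument applies to negative times.

Hence $u=w+\zeta\in L^5(\mathbb R;L^{10})$, and $\Box(u-z)=-u^5\in L^1(\mathbb R;L^2)$. The Duhamel integral for $u-z$, pulled back by the free flow, therefore converges in $\dot H^1\times L^2$ as $t\to\pm\infty$. Its limits are the data of $v_\pm$. ∎

## References

- [BG] H. Bahouri, P. Gérard, *High frequency approximation of solutions to critical nonlinear wave equations*, Amer. J. Math. 121 (1999).
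- [Bo] J. Bourgain, *Global wellposedness of defocusing critical nonlinear Schrödinger equation in the radial case*, J. Amer. Math. Soc. 12 (1999).
- [Br1] B. Bringmann, *Almost-sure scattering for the radial energy-critical nonlinear wave equation in three dimensions*, Anal. PDE 13 (2020).
- [Br2] B. Bringmann, *Almost sure scattering for the energy critical nonlinear wave equation*, Amer. J. Math. 143 (2021).
- [BT] N. Burq, N. Tzvetkov, *Probabilistic well-posedness for the cubic wave equation*, J. Eur. Math. Soc. 16 (2014).
- [DLM] B. Dodson, J. Lührmann, D. Mendelson, *Almost sure scattering for the 4D energy-critical defocusing nonlinear wave equation with radial data*, Amer. J. Math. 142 (2020); see also arXiv:1802.03795.
- [GSV] J. Ginibre, A. Soffer, G. Velo, *The global Cauchy problem for the critical nonlinear wave equation*, J. Funct. Anal. 110 (1992).
- [KM] C. Kenig, F. Merle, *Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation*, Acta Math. 201 (2008).
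- [KT] M. Keel, T. Tao, *Endpoint Strichartz estimates*, Amer. J. Math. 120 (1998).
- [La] M. Latocca, *Almost sure existence of global solutions for supercritical semilinear wave equations*, arXiv:1809.07061.
- [LM] J. Lührmann, D. Mendelson, *Random data Cauchy theory for nonlinear wave equations of power-type on $\mathbb R^3$*, Comm. PDE 39 (2014).
- [Na] K. Nakanishi, *Scattering theory for the nonlinear Klein–Gordon equation with Sobolev critical power*, Int. Math. Res. Not. (1999).
- [OP] T. Oh, O. Pocovnicu, *Probabilistic global well-posedness of the energy-critical defocusing quintic nonlinear wave equation on $\mathbb R^3$*, J. Math. Pures Appl. 105 (2016); arXiv:1502.00575.
- [Po] O. Pocovnicu, *Almost sure global well-posedness for the energy-critical defocusing nonlinear wave equation on $\mathbb R^d$, $d=4$ and $5$*, J. Eur. Math. Soc. 19 (2017).
- [Se1] D. Serre, *Divergence-free positive symmetric tensors and fluid dynamics*, Ann. Inst. H. Poincaré Anal. Non Linéaire 35 (2018); arXiv:1705.00331.
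- [Se2] D. Serre, *Compensated integrability. Applications to the Vlasov–Poisson equation and other models in mathematical physics*, arXiv:1803.02641.
- [Se3] D. Serre, *Hard spheres dynamics: weak vs strong collisions*, Arch. Ration. Mech. Anal. 240 (2021).
- [Sh] R. Shen, *Inward/outward energy theory of non-radial solutions to 3D semi-linear wave equation*, Adv. Math. 374 (2020).
- [Sp] M. Spitz, *On the almost sure scattering for the energy-critical cubic wave equation with supercritical data*, arXiv:2202.05224.
- [SS] J. Shatah, M. Struwe, *Geometric Wave Equations*, Courant Lecture Notes 2 (1998).
- [SX] C. Sun, B. Xia, *Probabilistic well-posedness for supercritical wave equations with periodic boundary condition on dimension three*, Illinois J. Math. 60 (2016).
- [Ta] T. Tao, *Spacetime bounds for the energy-critical nonlinear wave equation in three spatial dimensions*, Dyn. Partial Differ. Equ. 3 (2006); arXiv:math/0601164.
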